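# Geometric Satake and $q$-weight multiplicities for symmetrizable Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the geometric Satake conjecture of Braverman, Finkelberg and Nakajima for the Coulomb branches of every quiver without loops. By folding, we extend it to every symmetrizable Kac–Moody algebra. We also prove the Kac–Moody analogue of Lusztig's theorem: the intersection cohomology of these Coulomb branches is given by the $q$-analogues of weight multiplicities. In particular, the Kostka–Foulkes polynomials attached to the dominant weights of an integrable highest weight module have nonnegative coefficients.

## 1. Introduction

### 1.1. Previous results

For a reductive group, the geometric Satake correspondence has two concrete outputs. The Mirković–Vilonen (MV) cycles form a basis of the irreducible representation $V(\lambda)$ of the dual group [MV]. The intersection cohomology (IC) stalks of Schubert varieties are the $q$-analogues of weight multiplicities [L1, Kat].

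Braverman and Finkelberg [BF] conjectured an affine version of the second statement, with instanton spaces as transversal slices. Braverman, Finkelberg and Nakajima proposed Coulomb branches as the slices for any symmetric Kac–Moody algebra, and conjectured the first statement for them [BFN2, Conj. 3.25]. The best previous results that we know are the following.

- The conjecture of [BFN2] holds in finite type (Krylov [Kr]) and in affine type A (Nakajima [N1]). Work of Muthiah and Nakajima on the stalks in affine type A is announced in [N2].
- The crystal and the IC stalks of untwisted affine zastava spaces were found in [BFG].
- Bouthier and Vasserot [BV] work on the infinite-dimensional affine Grassmannian of a Kac–Moody group. They count top-dimensional MV cycles in symmetrizable type, and obtain an equivalence of abelian categories in affine type. Their fibre functor produces $V(\lambda)$ as a graded vector space. They do not construct the Lie algebra action geometrically, and they leave parity vanishing of the stalks open.
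- The Kac–Moody $q$-analogues are Kostka–Foulkes polynomials [Vi]. Slofstra [Sl] proved their positivity in affine type, with partial results in indefinite type.
- Coulomb branches of general quivers are studied in [We, Be, MW2, Web].

### 1.2. New results

Fix a finite quiver without loops, with vertex set $J$ and $n_{\tau\tau'}$ arrows $\tau\to\tau'$. Put $c_{\tau\tau'}=2\delta_{\tau\tau'}-n_{\tau\tau'}-n_{\tau'\tau}$. Let $\sigma$ be an automorphism such that no arrow joins two vertices of the same orbit. The conjecture of [BFN2] concerns the case $\sigma=1$.

Let $I=J/\sigma$ and $d_i=\#i$. Identify $\mathbb N^I$ with $(\mathbb N^J)^\sigma$, so that $\alpha_i=\sum_{\tau\in i}\tau$. Let $\mathfrak g$ be the Kac–Moody algebra with Cartan matrix
$$a_{ij}=\langle h_i,\alpha_j\rangle=\sum_{\tau'\in j}c_{\tau\tau'}\qquad(\tau\in i).$$
Every symmetrizable Cartan matrix arises this way [L2, 14.1.2].

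Let $\lambda$ be a dominant integral weight and $v\in\mathbb N^I$. Put $\lambda_i=\langle h_i,\lambda\rangle$, $\mu=\lambda-v$ and $|v|=\sum_{i\in I}v_i$. If $\sigma=1$, let $\mathcal M=\mathcal M^v_\lambda$ be the Coulomb branch with dimension vector $v$ and framing $(\lambda_i)$. In general we fold as in [BFN2, §4], and let $\mathcal M$ be the main component of the $\sigma$-fixed locus (§3).

The variety $\mathcal M$ is affine of dimension $2|v|$, and $T=(\mathbb C^\times)^I$ acts on it. For a cocharacter $\chi$ of $T$, let $j:\mathfrak A_\chi\hookrightarrow\mathcal M$ be the attracting set, and let $\Phi_\chi=H^*(\mathfrak A_\chi,j^!\mathrm{IC})$ be the hyperbolic stalk. Call $\chi$ *positive* if all its exponents are positive.

**Theorem A.** *Let $\chi$ be generic.*

1. *The set $\mathcal M^T=\mathcal M^\chi$ is a single point $o$ if $V(\lambda)_\mu\ne0$, and is empty otherwise.*
2. *$\mathfrak A_\chi$ has pure dimension $|v|$, and its intersection with each symplectic leaf is Lagrangian. The space $\Phi_\chi$ lies in degree $0$, equals $H^{BM}_{2|v|}(\mathfrak A_\chi)$, and has dimension $\dim V(\lambda)_\mu$.*
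3. *For positive $\chi$, the sum $\bigoplus_v\Phi_\chi\otimes\mathbb C$ is a $\mathfrak g$-module isomorphic to $V(\lambda)$, with the summands as weight spaces. The element $\sum d_ie_i$ sends a cycle to its divisor at infinity. The irreducible components of the attracting sets form a perfect basis.*

Define Lusztig's polynomials $m_\lambda^\mu(q)$ by
$$\sum_\mu m_\lambda^\mu(q)e^\mu=\frac{\sum_{w\in W}(-1)^{\ell(w)}e^{w(\lambda+\rho)-\rho}}{\prod_{\alpha>0}(1-qe^{-\alpha})^{\operatorname{mult}\alpha}}.$$
We use mixed Hodge modules [Sa]. On a variety of dimension $2d$, we normalize $\mathrm{IC}$ to be $\mathbb Q(d)[2d]$ on the smooth locus. It is then self-dual and pure of weight $0$. Put
$$E(X,\mathcal F)=\sum_{k,l}(-1)^k\dim\operatorname{Gr}^W_lH_c^k(X,\mathcal F)\,q^{l/2}.$$

**Theorem B.** *For all $\lambda$ and $v$ we have $E(\mathcal M,\mathrm{IC})=m_\lambda^\mu(q)$. If $\mu$ is a dominant weight of $V(\lambda)$, then the stalk $\mathrm{IC}_o$ has no odd cohomology, and*
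$$\sum_k\dim H^{-2k}(\mathrm{IC}_o)\,q^k=m_\lambda^\mu(q).$$

**Corollary C.** *For every symmetrizable Kac–Moody algebra and every dominant weight $\mu$ of $V(\lambda)$, we have $m_\lambda^\mu(q)\in\mathbb N[q]$.*

We also obtain an MV basis of $U(\mathfrak n)^*$ with nonnegative structure constants (Corollary 6.2).

We do not construct a monoidal category of sheaves. We also do not compare our spaces with those of [BF], [BV] and [NW], or our operators with the provisional ones of [N1].

### 1.3. Method

We use no Kac–Moody group. Hamiltonian flows supply the homogeneity that a loop group normally provides. The Serre relations follow from a Leibniz rule and from the commutation of two boundary operators.

Several ingredients are adapted from earlier work:

- compactified zastava and defect maps [BFN2, MYZ, MW2, Sh];
- raising operators as hyperplane sections, and fusion of cycles [Va, BKK];
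- the use of ampleness [BFG], and reduction to rank one [BG, N1];
- Drinfeld's degeneration of the graph of a torus action [DG];
- the purity argument of §7.1 [FFKM, BFGM].

## 2. Coulomb branches and zastava

In this section we ignore $\sigma$. Thus $v,\lambda\in\mathbb N^J$ are arbitrary and $T=(\mathbb C^\times)^J$.

### 2.1. Monopole operators

Let $S=\bigsqcup S_\tau$ be a set with $v_\tau$ elements of colour $\tau$, and take variables $w_a,u_a$ for $a\in S$. Let $\mathfrak S_v$ be the group of colour-preserving permutations and $\Lambda_v=\mathbb C[w]^{\mathfrak S_v}$. Then $\mathbb A^v=\operatorname{Spec}\Lambda_v$ is the space of coloured effective divisors of degree $v$ on $\mathbb A^1$.

For $a\ne a'$ of colours $\tau,\tau'$ put
$$\zeta(a|a')=(w_{a'}-w_a)^{n_{\tau\tau'}-\delta_{\tau\tau'}},$$
and extend $\zeta$ multiplicatively to pairs of disjoint subsets. Write $u_\Gamma=\prod_{a\in\Gamma}u_a$ and $w_\Gamma^\lambda=\prod_{a\in\Gamma}w_a^{\lambda_{\tau(a)}}$. For $0\le m\le v$ and $f\in\Lambda_m\otimes\Lambda_{v-m}$ set
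$$M_m(f)=\sum_{\Gamma\subset S,\ \deg\Gamma=m}f(\Gamma|\Gamma^c)\,\zeta(\Gamma|\Gamma^c)\,u_\Gamma .$$
Define the $\Lambda_v$-modules
$$\mathcal E_m^+=\{M_m(f)\},\qquad \mathcal E_m^-=\{u_S^{-1}M_{v-m}(f\,w^\lambda_{\Gamma^c})\}.$$

We use the following known facts about $\mathcal A_\lambda=\mathbb C[\mathcal M_\lambda^v]$.

**(C1)** [BFN1, §§5–6; BFN2, App. A]. The ring $\mathcal A_\lambda$ is a Poisson subalgebra of $\mathbb C(w)[u^{\pm1}]^{\mathfrak S_v}$, flat over $\Lambda_v$. Here $\{w_a,u_a\}=u_a$, and all other pairs of variables commute. Let $\gamma\in\mathbb Z^S$ be an exponent of maximal Euclidean length in an element $\sum F_\gamma u^\gamma$ of $\mathcal A_0$. The localization formula for the Schubert filtration gives
$$F_\gamma\in\zeta_\gamma\,\mathbb C[w]^{\operatorname{Stab}\gamma},\qquad \zeta_\gamma=\prod_{a\ne a'}\zeta(a|a')^{\max(\gamma_a-\gamma_{a'},0)}.$$

**(C2)** [We, MW2]. The algebra $\mathcal A_\lambda$ is generated by the $\mathcal E_m^\pm$.

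**(C3)** [Be; Kal, Thms. 2.3, 2.5]. The variety $\mathcal M_\lambda^v$ has symplectic singularities. Hence it has finitely many symplectic leaves, and the normalization of each leaf closure has symplectic singularities. In particular these normalizations are klt.

The torus $T$ scales the $u_a$ according to their colours. A cocharacter is *generic* if it has nonzero weight on every $\mathcal E^+_m$ with $m\neq0$.

### 2.2. Zastava

Put $R_0=\Lambda_v$ and $R_n=(\sum_m\mathcal E_m^+)^n$.

**Lemma 2.1.** *$R_n$ is the set of elements of $\mathcal A_0$ whose exponents all lie in $[0,n]^S$.*

*Proof.* Take such an element, and an exponent $\gamma$ of maximal length. Put $\Gamma_l=\{a:\gamma_a\ge l\}$ for $1\le l\le n$.

In a product $\prod_lM_{\deg\Gamma_l}(f_l)$, the longest exponents come from nested chains of subsets. They form the orbit $\mathfrak S_v\gamma$. The coefficient of $u^\gamma$ is $\zeta_\gamma\prod_lf_l(\Gamma_l|\Gamma_l^c)$, and these coefficients span $\zeta_\gamma\mathbb C[w]^{\operatorname{Stab}\gamma}$.

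By (C1), we can therefore remove the orbit of $\gamma$ by subtracting an element of $R_n$. Induction finishes the proof. ∎

Let $R=\bigoplus_nR_n$ and $\bar Z^v=\operatorname{Proj}R$. This variety is irreducible and projective over $\mathbb A^v$. The elements $1,u_S\in R_1$ give sections $\theta^-,\theta^+$ of $\mathcal O(1)$. Put
$$Z^v=\{\theta^-\ne0\},\qquad \mathring Z^v=\{\theta^-\theta^+\neq0\}.$$

By Lemma 2.1, $\mathbb C[Z^v]$ is the Poisson algebra $\mathcal A^+=\mathcal A_0\cap\mathbb C(w)[u]$. By (C2), $\mathcal A^+\subset\mathcal A_\lambda\subset\mathcal A^+[u_S^{-1}]=\mathcal A_0$. So there is a Poisson map
$$p:\mathcal M^v_\lambda\to Z^v,$$
which is an isomorphism over $\mathring Z^v=\mathcal M^v_0$.

We write $\varpi$ for all the maps to $\mathbb A^v$. On zastava spaces, a subscript $0$ denotes the fibre over the divisor supported at $0$.

For $x\in\bar Z^v$, let $\operatorname{wt}^+(x)$ be the set of $m$ such that some element of $\mathcal E^+_m$ is nonzero at $x$. For $x\in\mathcal M^v_\lambda$, define $\operatorname{wt}^\pm(x)$ in the same way.

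**Lemma 2.2 (factorization).** *Let $v=v'+v''$, and restrict to pairs of divisors $(D',D'')$ with disjoint supports.*

- *The pull-back of $\bar Z^v$ along the étale addition map is $\bar Z^{v'}\times\bar Z^{v''}$.*
- *If $D''$ also avoids $0$, the pull-back of $\mathcal M^v_\lambda$ is $\mathcal M_\lambda^{v'}\times\mathring Z^{v''}$.*

*These identifications are the identity in the coordinates $(w,u)$. The sections $\theta^\pm$ multiply, and the sets $\operatorname{wt}^\pm$ add.*

*Proof.* A subdivisor of $D'+D''$ is a pair of subdivisors. So after base change, $\Lambda_m\otimes\Lambda_{v-m}$ splits into factors indexed by $m'+m''=m$.

Write $S=S'\sqcup S''$ and $\Gamma=\Gamma'\sqcup\Gamma''$. The cross term $\zeta(\Gamma'|S''\setminus\Gamma'')\,\zeta(\Gamma''|S'\setminus\Gamma')$ is a unit in the corresponding factor, and can be absorbed into $f$. The same holds for the framing factors from $S''$ when $D''$ avoids $0$. Hence $\mathcal E_m^\pm$ becomes $\sum_{m'+m''=m}\mathcal E^\pm_{m'}\mathcal E^\pm_{m''}$. ∎

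In particular, factorization is Poisson, associative, commutative and compatible with $p$.

Translation $w_a\mapsto w_a+t$ acts on $\bar Z^v$. Given rational functions $g_\tau(z)$, the *twist* $u_a\mapsto g_{\tau(a)}(w_a)u_a$ acts over the divisors avoiding their zeros and poles. On the fibre over $D$, twists act through the connected group $\prod_\tau\mathcal O(D_\tau)^\times$. They therefore preserve each irreducible component of the fibre.

### 2.3. Defect

Write $u_a=x_a/y_a$, and regard $R_n$ as a space of forms of degree $n$ in each pair $(x_a,y_a)$. Let $v=v'+\beta$ and $S=S'\sqcup D$. Consider two substitutions:

- $(x_a,y_a)\mapsto(0,1)$ for $a\in D$, and $x_a\mapsto x_a/\zeta(a|D)$ for $a\in S'$;
- $(x_a,y_a)\mapsto(1,0)$ for $a\in D$, and $y_a\mapsto y_a/\zeta(D|a)$ for $a\in S'$.

They send $M_m(f)$ respectively to
$$M_m\big(f(\Gamma|\Gamma^c\cup D)\big),\qquad M_{m-\beta}\big(f(D\cup\Gamma|\Gamma^c)\big),$$
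where operators with an index out of range are zero. So they define proper maps
$$\iota^+,\iota^-:\bar Z^{v'}\times\mathbb A^\beta\to\bar Z^v .$$

The formulas show the following.

- The maps $\iota^\pm$ commute with each other and are additive in $D$.
- For fixed $D$ they are closed embeddings, and $\iota^+:Z^{v'}\to Z^v$ is Poisson.
- Under factorization, adding defect to the product is the same as adding it to one factor and twisting the other.

**Lemma 2.3.** *The zero set of $\theta^\pm$ is the union of the images of $\iota^\pm$ with $\beta$ a simple root. Every point of $\bar Z^v$ is uniquely of the form $\iota^-(\iota^+(x,D^+),D^-)$ with $x$ in some $\mathring Z^{v'}$.*

*Proof.* By Lemma 2.1, $R/\theta^\pm R$ is torsion free over $\Lambda_v$. So every component of $\{\theta^\pm=0\}$ dominates $\mathbb A^v$.

Over divisors with distinct points, $\bar Z^v$ has fibre $(\mathbb P^1)^S$, with $\theta^-=\prod y_a$ and $\theta^+=\prod x_a$. The first claim is clear there. It follows everywhere because $\iota^\pm$ is proper.

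Existence of the decomposition now follows by induction. For uniqueness, note that $\operatorname{wt}^+$ of the point has least element $\deg D^-$ and greatest element $v-\deg D^+$. For these two values of $m$, the ratios $M_m(f)/M_m(1)$ recover $D^-$ and $D^+$. Then $x$ is determined. ∎

### 2.4. Isotropy

For positive $\chi$ write $\mathfrak A=\mathfrak A_\chi$. It is the zero set of the $\mathcal E_m^-$ with $m\ne0$. By (C2), $p$ restricts to a closed embedding of $\mathfrak A$.

**Lemma 2.4.**

1. *Let $x\in\mathcal M$, and let $D''$ be the part of $\varpi(x)$ away from $0$. Then $\deg D''\in\operatorname{wt}^+(x)\cap\operatorname{wt}^-(x)$.*
2. *For generic $\chi$, the set $\mathcal M^\chi=\mathcal M^T$ has at most one point, and $\mathfrak A_\chi\subset\varpi^{-1}(0)$. The intersection of $\mathfrak A_\chi$ with any leaf is isotropic.*
3. *If $\lambda_\tau\ge v_\tau$ for all $\tau$, then $\mathring Z^v_0\subset\mathfrak A$.*
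4. *The intersection of any fibre of $\mathring Z^v\to\mathbb A^v$ with any leaf is isotropic.*

*Proof.* (1) follows from Lemma 2.2, since $u_{S''}$ is invertible on $\mathring Z^{v''}$.

(2) At a $\chi$-fixed point, all $\mathcal E_m^\pm$ with $m\neq0$ vanish. By (1) the point lies over $0$, so by (C2) it is unique. Since $\varpi$ is $T$-invariant, $\mathfrak A_\chi$ also lies over $0$.

Let $(L,\omega)$ be a leaf and $Y$ the normalization of $\bar L$. Let $\tilde C$ be an equivariant resolution of the closure in $Y$ of a component of $\mathfrak A_\chi\cap L$. Reflexive forms on klt varieties have functorial pull-backs [Ke, Thm. 5.2]. So $\omega$ pulls back to a regular $\chi$-invariant form on $\tilde C$.

The dense Białynicki-Birula cell of $\tilde C$ retracts onto a fixed component $F$. By invariance, the form on this cell is pulled back from $F$. But $F$ maps to a single point of $Y$, so the form vanishes on $F$ by functoriality.

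(3) For $a\in S_\tau$, the power $w_a^{v_\tau}$ lies in the ideal generated by the symmetric polynomials of positive degree. So $\mathcal E_m^-$ vanishes over $0$ for $m\ne0$.

(4) For the fibre over $0$, use (2) and (3). The general case follows by translation and factorization. ∎

## 3. Folding and hyperbolic stalks

Now let $v$ and $\lambda$ be $\sigma$-invariant. Then $\sigma$ acts on all the varieties of §2 by permuting the variables. From now on $\mathbb A^v$ denotes the fixed locus $\prod_{i\in I}\operatorname{Sym}^{v_i}\mathbb A^1$, and $T=(\mathbb C^\times)^I$.

Consider the divisors consisting of $|v|$ distinct nonzero points. Over them, the fixed locus in $\bar Z^v$ is a bundle with fibre $(\mathbb P^1)^{|v|}$. A factor of colour $i$ is the diagonal in $(\mathbb P^1)^{d_i}$. The fixed locus in $\mathcal M$ has fibre $(\mathbb C^\times)^{|v|}$.

The closures of these loci, with the reduced structure, are the *main components*. **From now on $\bar Z^v$, $Z^v$, $\mathring Z^v$ and $\mathcal M$ denote the main components.** They are irreducible of dimension $2|v|$.

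The map $p$, factorization, translation, $\sigma$-invariant twists and defect maps are $\sigma$-equivariant and preserve these generic loci. So they restrict to the main components. The index $m$ in $\mathcal E_m^\pm$ still ranges over $\mathbb N^J$.

A *Hamiltonian vector field* will mean that of a $\sigma$-invariant function. It is tangent to the fixed locus, hence to each of its irreducible components.

The connected components of the fixed loci of leaves are smooth and symplectic. By averaging, their tangent spaces are spanned by Hamiltonian vector fields. So $\mathcal M$ is a finite union of such components, which we call its leaves. The closure of a leaf is a union of leaves.

**Lemma 3.1.** *Lemma 2.3 holds for the main components, with simple roots $\alpha_i$. The fibre $\bar Z_0^v$ has pure dimension $|v|$, and $\mathring Z_0^v$ is dense in it.*

*Proof.* Let $L$ be any component of the fixed locus of a leaf of the unfolded $\mathring Z^v$. The fibres of $L\to\mathbb A^v$ are isotropic by Lemma 2.4(4). Hence $\dim L\le|v|+\frac12\dim L$, and these fibres have dimension at most $|v|$.

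By the uniqueness in Lemma 2.3, a $\sigma$-fixed point has $\sigma$-fixed data $x,D^\pm$. So the fibres of $\{\theta^\pm=0\}\to\mathbb A^v$ have dimension less than $|v|$. Every component of this divisor therefore dominates $\mathbb A^v$, and the proof of Lemma 2.3 applies.

Finally, every component of $\bar Z^v_0$ has dimension at least $|v|$, because $\bar Z^v$ is irreducible of dimension $2|v|$. ∎

**Lemma 3.2.** *Let $\chi$ be generic and let $Y$ be the closure of a leaf of $\mathcal M$. Then $Y\cap\mathfrak A_\chi$ is empty or has pure dimension $\frac12\dim Y$.*

*Proof.* By Lemma 2.4(2), both $Y\cap\mathfrak A_\chi$ and $Y\cap\mathfrak A_{\chi^{-1}}$ have dimension at most $\frac12\dim Y$.

Take the closure of $\{(y,\chi(t)y,t):t\ne0\}$ in $Y\times Y\times\mathbb A^1$. Its fibre at $t=0$ has pure dimension $\dim Y$. Evaluating homogeneous functions shows that this fibre lies in $\mathfrak A_\chi\times\mathfrak A_{\chi^{-1}}$. It contains $(x,o)$ for every $x\in Y\cap\mathfrak A_\chi$. So $Y\cap\mathfrak A_\chi$ has dimension at least $\frac12\dim Y$ at $x$. ∎

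The local flows of a vector field are analytic automorphisms, so they preserve IC. In particular, the cohomology sheaves of IC are locally constant along leaves. We also need a relative version.

**Lemma 3.3.** *Let $\pi:X\to Y$ be a map of affine varieties, and let $\xi$ be a vector field on $X$ lifting one on $Y$. Suppose the algebra $\mathbb C[X]$ is generated by a finitely generated $\xi$-stable $\mathbb C[Y]$-submodule. Then, wherever the flow on $Y$ is defined, it lifts to the whole preimage in $X$.*

*Proof.* Generators of the submodule embed $X$ in $Y\times\mathbb C^r$. The equations of the flow are linear in the coordinates of $\mathbb C^r$. ∎

**Lemma 3.4.** *Let $X$ be irreducible of dimension $2d$, and let $A\subset X$ be closed of pure dimension $d$. Suppose $A$ is covered by finitely many disjoint, smooth, connected, locally closed subvarieties $L\subset X$. Suppose that $2\dim(A\cap L)\le\dim L$, and that $\mathrm{IC}_X$ has locally constant cohomology along each $L$. Then*
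$$H_c^k(A,\mathrm{IC}_X)=0\ \ (k>0),\qquad H_c^0(A,\mathrm{IC}_X)=H_c^{2d}(A)(d).$$

*Proof.* Let $A^\circ$ be the intersection of $A$ with the open $L$. It is dense in $A$.

Along any other $L$, the complex IC lies in degrees less than $-\dim L$. Hence $H_c^k(A\setminus A^\circ,\mathrm{IC})=0$ for $k\ge0$.

It remains to see that the connecting map
$$H_c^{-1}(A\setminus A^\circ,\mathrm{IC})\to H_c^0(A^\circ,\mathrm{IC})=H_c^{2d}(A)(d)$$
vanishes. Its source has weights at most $-1$, and its target is pure of weight $0$. ∎

**Corollary 3.5.** *For generic $\chi$, the space $H_c^*(\mathfrak A_\chi,\mathrm{IC})$ has degree $0$ and weight $0$. Its dual is $\Phi_\chi=H^{BM}_{2|v|}(\mathfrak A_\chi)$. Its dimension does not depend on $\chi$.*

*Proof.* Lemma 3.4 applies to $\mathfrak A_\chi$ and to $\mathfrak A_{\chi^{-1}}$. Braden's theorem [Br, DG] says that $H_c^k(\mathfrak A_\chi,\mathrm{IC})$ is dual to $H_c^{-k}(\mathfrak A_{\chi^{-1}},\mathrm{IC})$. So only degree $0$ survives.

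The dimension is thus an Euler characteristic. It equals that of $\mathrm{IC}_o$, since $\chi$ has no other fixed point. ∎

## 4. The algebra of cycles

Let $B_v$ be the set of irreducible components of $\bar Z_0^v$. Let $\mathcal H_v$ be the complex vector space with basis $[b]$, $b\in B_v$, and put $\mathcal H=\bigoplus\mathcal H_v$. Write $\iota_i^\pm$ for adding the defect $\alpha_i$ at the point $0$.

By Lemma 3.1, every component of $b\cap\{\theta^\pm=0\}$ is $\iota^\pm_i(b')$ for a unique $i$ and a unique $b'\in B_{v-\alpha_i}$. Define $e_i,e_i^*:\mathcal H_v\to\mathcal H_{v-\alpha_i}$ by
$$\operatorname{div}_b(\theta^-)=\sum_id_i\,\iota_{i*}^-\,e_i[b],\qquad \operatorname{div}_b(\theta^+)=\sum_id_i\,\iota^+_{i*}\,e_i^*[b].$$
These operators have nonnegative matrix entries.

Exchange $x_a$ with $y_a$ and reverse all arrows. This identifies the zastava of the two quivers. It exchanges $\mathcal E^+_m$ with $\mathcal E^+_{v-m}$, and $\iota^+$ with $\iota^-$ up to signs that lie in $T$. So it exchanges $e_i$ with $e_i^*$. We call this *the symmetry*.

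We now define a product. Let $b_1\in B_{v_1}$ and $b_2\in B_{v_2}$. Pull $\bar Z^{v_1+v_2}$ back to the line of divisors $v_1[0]+v_2[t]$, $t\in\mathbb A^1$. Over $t\ne0$, factorization and translation identify the result with $\bar Z_0^{v_1}\times\bar Z^{v_2}_0\times\mathbb C^\times$. Let $\mathcal Y(b_1,b_2)$ be the closure of $b_1\times b_2\times\mathbb C^\times$, and put
$$[b_1][b_2]=\operatorname{div}_{\mathcal Y(b_1,b_2)}(t).$$
The structure constants lie in $\mathbb N$, and the point $\bar Z^0$ is a unit.

**Lemma 4.1.** *The operators $e_i$ commute with the $e_j^*$, and they are derivations of $\mathcal H$.*

*Proof.* Intersections with two Cartier divisors having no common component commute at the level of cycles [Fu, Thm. 2.4]. Apply this to $\theta^-$ and $\theta^+$ on $b$. The components $\iota_i^-\iota_j^+(b'')$ are distinct for distinct $(i,j,b'')$, so $e_ie_j^*=e_j^*e_i$.

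Next apply it to $t$ and $\theta^-$ on $\mathcal Y(b_1,b_2)$. They have no common component, by Lemma 3.1. So $\operatorname{div}\theta^-$ is the closure of its part over $t\ne0$. In each fibre, that part is
$$\operatorname{div}_{b_1}(\theta^-)\times b_2+b_1\times\operatorname{div}_{b_2}(\theta^-).$$

Twists preserve components. So the closure of $\iota_i^-(b_1')\times b_2\times\mathbb C^\times$ is the image of $\mathcal Y(b_1',b_2)$ under the closed embedding that adds the defect $\alpha_i[0]$. The same holds for the second factor, with the defect $\alpha_i[t]$. Intersecting with $t=0$ gives the Leibniz rule. ∎

By Lemmas 3.1 and 3.2, $p$ identifies $\mathfrak A\subset\mathcal M^v_\lambda$ with a union of components of $Z_0^v$. Their closures form a subset $B(\lambda)_v\subset B_v$. Explicitly,
$$b\in B(\lambda)_v\iff M_m(f\,w^\lambda_{\Gamma^c})\big|_b=0\ \text{ for all } f\text{ and all }m\ne v.\tag{1}$$

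Let $\mathcal V(\lambda)\subset\mathcal H$ be the span of these components. By Corollary 3.5 it is $\bigoplus_v\Phi_\chi\otimes\mathbb C$ for positive $\chi$.

The map $\iota^-$ does not change $\Gamma^c$, so (1) shows that each $e_i$ preserves $\mathcal V(\lambda)$. By Lemma 2.4(3),
$$B(\lambda)_v=B_v\quad\text{if }\lambda_i\ge v_i\text{ for all }i.\tag{2}$$

## 5. Reduction to rank one

Fix $i\in I$ and $\tau\in i$. Let $\mathbb N^i\subset\mathbb N^J$ be the set of vectors supported on the orbit $i$. In the unfolded variables put
$$Q(z)=\prod_{a\in S_\tau}(z-w_a),\qquad C(z)=z^{\lambda_i}\prod_{a\notin S_\tau}(z-w_a)^{-c_{\tau\tau(a)}}.$$
The degree of $C$ is $N=\lambda_i-\sum_{j\ne i}a_{ij}v_j$.

For $a\in S_\tau$ put $u_a'=\zeta(a|S\setminus S_\tau)u_a$. The pairs $(w_a,u'_a)$ have the standard brackets and commute with $C$. Define polynomials $P^\pm$ of degree less than $v_i$ by
$$P^+(w_a)=u'_a,\qquad P^-(w_a)=-C(w_a)/u'_a .$$
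Their coefficients lie in $\mathcal E^\pm_\tau$, and $Q\hat Q-P^+P^-=C$ for a polynomial $\hat Q$. On the folded spaces, these polynomials do not depend on the choice of $\tau\in i$.

We use the following description of the one-vertex case.

**(C4)** [BFN2, Thm. 3.10 and App. B; MW1]. The Coulomb branch of the one-vertex quiver with dimension $r$ and framing $N$ is
$$\mathcal N(N,r)=\{(Q,P^+,P^-,\hat Q):\ Q\text{ monic of degree }r,\ \deg P^\pm<r,\ Q\hat Q-P^+P^-=z^N\}.$$
Its leaves are the sets $L_k$, $0\le k\le\min(r,N/2)$, on which the four entries have greatest common divisor $z^k$. The leaf $L_k$ has dimension $2(r-k)$.

If $z^N$ is replaced by a monic polynomial $C$ with central coefficients, the brackets among the coefficients of $Q,P^\pm$ are polynomials in these coefficients and those of $C$. They specialize to the brackets of $\mathcal N(N,r)$.

### 5.1. The function $\varepsilon_i$

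For a polynomial $g$, let $\phi^\pm(g)$ be the sum of the finite residues of $gP^\pm/Q$. Let $f$ be a symmetric polynomial in $k$ variables, and let $\operatorname{disc}$ be their discriminant. The definitions give
$$M_{k\tau}(f(\Gamma))=\pm\tfrac1{k!}(\phi^+)^{\otimes k}(f\cdot\operatorname{disc}).\tag{3}$$
These elements generate $\mathcal E^+_{k\tau}$ over $\Lambda_v$. The same formula with $\phi^-$ gives generators of $\mathcal E^-_{k\tau}$. Since there are no arrows inside $i$, we also have $\mathcal E_m^\pm=\prod_{\tau\in i}\mathcal E^\pm_{m_\tau\tau}$ for $m\in\mathbb N^i$.

At a point $x$ of $\mathcal M$, let $Q_1$ be the reduced denominator of $P^\pm/Q$, and let $\varepsilon^\pm(x)$ be its degree. The function $\varepsilon^+$ is also defined on $Z^v$.

The functional $\phi^\pm$ induces a nondegenerate form on $\mathbb C[z]/Q_1$. For $k>\deg Q_1$, the Vandermonde determinant vanishes in $(\mathbb C[z]/Q_1)^{\otimes k}$, so (3) vanishes. For $k=\deg Q_1$ and $f=1$, the expression (3) is a nonzero Gram determinant. Hence
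$$\operatorname{wt}^\pm(x)\cap\mathbb N^i\ \text{ has greatest element }\ \varepsilon^\pm(x)\,\alpha_i.\tag{4}$$

For $b\in B_v$, let $\varepsilon_i(b)$ be the generic value of $\varepsilon^+$ on $b$. It is the largest $k$ such that $\mathcal E^+_{k\alpha_i}$ does not vanish on $b$.

**Lemma 5.1.** *We have $e_i^k[b]\ne0$ if and only if $k\le\varepsilon_i(b)$.*

*Proof.* If $b'$ occurs in $e_i[b]$, then $\iota_i^-(b')\subset b$. So $\varepsilon_i(b')\le\varepsilon_i(b)-1$.

Now let $n=\varepsilon_i(b)\geq1$. By (4), the closure of a generic $T$-orbit in $b$ contains a point with $\operatorname{wt}^+=\{n\alpha_i\}$. This point lies on some component $\iota_j^-(b')$ of $b\cap\{\theta^-=0\}$. Necessarily $j=i$ and $\varepsilon_i(b')\ge n-1$.

Since $e_i$ has nonnegative entries, the lemma follows by induction. ∎

### 5.2. Strings

**Proposition 5.2.** *Let $0\le n\le v_i$, $v^\flat=v-n\alpha_i$ and $\kappa=\langle h_i,\lambda-v^\flat\rangle$. If $n>\kappa$, no $b\in B(\lambda)_v$ has $\varepsilon_i(b)=n$. If $n\le\kappa$, there is a bijection*
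$$\{b\in B(\lambda)_v:\varepsilon_i(b)=n\}\ \longrightarrow\ \{b^\flat\in B(\lambda)_{v^\flat}:\varepsilon_i(b^\flat)=0\}$$
*such that $e_i^n[b]$ is a positive multiple of $[b^\flat]$.*

*Proof.* **Step 1: a locally trivial map.** Let
$$X=\{x\in\mathcal M:\operatorname{wt}^-(x)\subset\mathbb N^i\}.$$
By Lemma 2.4(1), $C=z^N$ on $X$. So we get a map $\pi:X\to\mathcal N=\mathcal N(N,v_i)$. By (4), $\mathfrak A=X\cap\{P^-=0\}$.

Grade functions by the cocharacter with exponent $0$ at $i$ and exponent $1$ elsewhere. Then $X$ is the zero set of the functions of negative degree. The ring $\mathbb C[X]$ is nonnegatively graded. By (3), its degree zero part is a quotient of $\mathbb C[\mathcal N]$.

Take a coefficient of $Q$ or $P^\pm$ and sum it over $\tau\in i$. The Hamiltonian vector field of this sum has degree zero, so it is tangent to $X$. The polynomials $Q,P^\pm$ for different $\tau\in i$ Poisson commute. So by (C4), this field lifts the corresponding Hamiltonian field on $\mathcal N$.

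Lemma 3.3 applies, using a sum of graded pieces as the submodule. The fields on $\mathcal N$ span the tangent spaces of the leaves. Composing their flows shows that $\pi$ is analytically locally trivial over each leaf $L$. The trivializations preserve every irreducible component of $\pi^{-1}(L)$.

**Step 2: the fibre.** Let $k=v_i-n$, so that $\kappa=N-2k$. Assume $\kappa\ge0$ and let $L=L_k$. Let $L^\circ\subset L$ be the dense open set where $Q_1=Q/z^k$ does not vanish at $0$.

Suppose $x\in X$ has $Q=z^kQ_1$ with $Q_1(0)\ne0$. Then $x$ factorizes as $(x',x'')$. Here $x'\in\mathcal M_\lambda^{v^\flat}$ lies over $0$, and $x''$ lies in the open set $U\subset\mathring Z^{n\alpha_i}$ of points whose divisor avoids $0$.

The polynomials $P^\pm$ are prime to $Q_1$. We have $\pi(x)\in L$ exactly when $z^k$ divides both of them, that is, when $\varepsilon^\pm(x)=n$. By Lemma 2.2 and (4), this means $\varepsilon^\pm(x')=0$. Thus
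$$\pi^{-1}(L^\circ)=K\times U,\qquad K=\{x'\in\mathfrak A\subset\mathcal M_\lambda^{v^\flat}:\varepsilon^+(x')=0\}.$$

A point of $L^\circ$ is determined by $Q_1$ and $P^+\bmod Q_1$. Up to a twist, these are the coordinates of $x''$. So the nonempty fibres of $\pi$ over $L^\circ$ are the sets $K\times\{x''\}$.

By Step 1, the components $Y$ of $\pi^{-1}(L)$ correspond bijectively to the components $K'$ of $K$. The map $Y\to L$ is locally trivial with fibre $K'$. Distinct components have distinct fibres over every point of $L$.

**Step 3: the bijection.** On $L^+=L\cap\{P^-=0\}$, the polynomial $Q/z^k$ divides $z^\kappa$. So $L^+$ is empty if $n>\kappa$.

If $n\le\kappa$, then $Q=z^{v_i}$ on $L^+$. In this case $L^+$ is a dense open subset of the $n$-dimensional space of polynomials $P^+/z^k$. Generically on it, $\varepsilon^+=n$.

The set $\mathfrak A$ is the union, over all leaves, of the sets $Y^+=Y\cap\pi^{-1}(L^+)$. Each nonempty $Y^+$ is irreducible of dimension $n+\dim K'$.

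This dimension is $|v|$ exactly when $K'$ is a component of the attracting set of $\mathcal M_\lambda^{v^\flat}$. Those components $K'$ are precisely the $b^\flat\in B(\lambda)_{v^\flat}$ with $\varepsilon_i(b^\flat)=0$. This gives the bijection, and also the emptiness for $n>\kappa$.

**Step 4: the operator $e_i^n$.** Assume $n\ge1$, and let $Y$ correspond to $b$ and $b^\flat$. Then $\dim Y=|v|+n$.

Consider the map $Q/z^k:Y\to\mathbb A^n$. Division by $z^k$ embeds $L$ in $\mathcal N(\kappa,n)$, which is flat over $\mathbb A^n$. So the fibres of this map have dimension at most $|v|$.

The curve $\{(z-t)^n\}\subset\mathbb A^n$ is cut out by $n-1$ equations. So every component of its preimage in $Y$ has dimension at least $|v|+1$, and therefore dominates the curve. Hence $Y^+$, which lies over $t=0$, is in the closure of the part over $t\ne0$.

By Step 2, it follows that $b\subset\mathcal Y(b^\flat,c)$ for some $c\in B_{n\alpha_i}$. Thus $[b]$ occurs in $[b^\flat][c]$.

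Since $e_i[b^\flat]=0$, the Leibniz rule shows that $e_i^n([b^\flat][c])$ is a multiple of $[b^\flat]$. All coefficients are nonnegative, so $e_i^n[b]$ is also a multiple of $[b^\flat]$. It is nonzero by Lemma 5.1. ∎

**Corollary 5.3.** *The kernel of $e_i^n$ on $\mathcal H$ is spanned by the $[b]$ with $\varepsilon_i(b)<n$. Moreover*
$$\bigcap_i\ker e_i=\bigcap_i\ker e_i^*=\mathcal H_0.$$

*Proof.* By (2), Proposition 5.2 applies to all of $B_v$. Let $r$ be the largest value of $\varepsilon_i$ among the terms of a nonzero $h\in\mathcal H_v$. Injectivity of $b\mapsto b^\flat$ gives $e_i^rh\ne0$. This proves the first claim.

So the joint kernel of the $e_i$ is spanned by basis elements. For $v\ne0$, each $b\in B_v$ is projective of positive dimension. The ample divisor $\{\theta^-=0\}$ therefore meets $b$, and some $e_i[b]$ is nonzero. The symmetry gives the claim for the $e_i^*$. ∎

## 6. Proof of Theorem A

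**Lemma 6.1.** *For $i\neq j$, the operator $s_{ij}=(\operatorname{ad}e_i)^{1-a_{ij}}e_j$ vanishes on $\mathcal H$.*

*Proof.* Put $v=(1-a_{ij})\alpha_i+\alpha_j$. We first show that $e_i^*[b]\ne0$ for all $b\in B_v$.

Suppose $e_i^*[b]=0$. By the symmetry, Lemma 5.1 and (4), $\mathcal E^+_m$ vanishes on $b$ whenever $0\ne v-m\in\mathbb N^i$.

Take $\lambda$ to be the $j$-th fundamental weight. If $v-m\notin\mathbb N^i$, then $w_{\Gamma^c}^\lambda$ is divisible by the unique variable $w_a$ of some colour in $j$. That variable vanishes on $b$. So $b\in B(\lambda)_v$ by (1).

With $n=\varepsilon_i(b)$, Proposition 5.2 gives $n\le-a_{ij}-2(v_i-n)$. Since $n\le v_i$, this implies $v_i\le-a_{ij}$, a contradiction.

Apply this to the opposite quiver. By the symmetry and Corollary 5.3, $e_i$ is injective on $\mathcal H_v$.

Let $\xi_i$ be left multiplication by the class of $\bar Z_0^{\alpha_i}=\mathbb P^1$. The Leibniz rule gives $[e_i,\xi_i]=1$. For $h\in\mathcal H_v$, the element
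$$\sum_{k\ge0}\frac{(-1)^k}{k!}\,\xi_i^ke_i^kh$$
is killed by $e_i$, so it is zero. Thus $\mathcal H_v=\xi_i\mathcal H_{v-\alpha_i}$.

The derivation $s_{ij}$ has degree $-v$, so it kills $\mathcal H_{\alpha_i}$ and $\mathcal H_{v-\alpha_i}$. It therefore kills $\mathcal H_v$.

For $h$ of any other degree, induction on the degree gives $e_l^*s_{ij}h=s_{ij}e_l^*h=0$ for all $l$. Since $s_{ij}h$ does not have degree zero, it vanishes by Corollary 5.3. ∎

**The $\mathfrak{sl}_2$-actions.** Let the Cartan subalgebra act on $\mathcal V(\lambda)\cap\mathcal H_v$ by the weight $\lambda-v$.

Fix $i$. Proposition 5.2 partitions $B(\lambda)$ into strings $b_0,\dots,b_\kappa$. Here $\varepsilon_i(b_n)=n$, the vector $e_i^n[b_n]$ is a nonzero multiple of $[b_0]$, and $\kappa\ge0$ is the $h_i$-weight of $b_0$.

By Corollary 5.3, for $n\ge1$ the vector $e_i[b_n]$ is a nonzero multiple of $[b_{n-1}]$ modulo basis elements with $\varepsilon_i<n-1$. This is the perfect basis property of [BK].

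By triangularity, the vectors $e_i^r[b_\kappa]$, $0\le r\le\kappa$, taken over all strings, form a basis of $\mathcal V(\lambda)$. Each such chain has $h_i$-weights $-\kappa,-\kappa+2,\dots,\kappa$. So there is an operator $f_i$ of weight $-\alpha_i$ making each chain an irreducible $\mathfrak{sl}_2$-module. It is determined by $e_i$ and $h_i$.

**The remaining relations.** Each space $\bigoplus_{k\in\mathbb Z}\mathcal V(\lambda)_{\mu+k\alpha_i}$ is finite dimensional, because its $h_i$-weights are bounded above and symmetric about $0$.

For $j\ne i$, the operator $e_j$ maps one such space to another. It is thus a vector of weight $a_{ij}\le0$ in a finite-dimensional $\mathfrak{sl}_2$-module of linear maps. By Lemma 6.1 it is killed by $(\operatorname{ad}e_i)^{1-a_{ij}}$. So it is a lowest weight vector, which means $[f_i,e_j]=0$.

Exchanging $i$ and $j$, we see that $f_j$ is a highest weight vector of weight $-a_{ij}$. Hence $(\operatorname{ad}f_i)^{1-a_{ij}}f_j=0$.

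By the Gabber–Kac theorem [Kac, Thm. 9.11], $\mathcal V(\lambda)$ is a $\mathfrak g$-module. It is integrable and lies in category $\mathcal O$, so it is completely reducible [Kac, Thm. 10.7]. By Corollary 5.3, its highest weight vectors span the line $\mathcal H_0$. Therefore $\mathcal V(\lambda)\cong V(\lambda)$, which is part (3) of Theorem A.

Part (2) now follows from Lemma 2.4(2), Lemma 3.2 and Corollary 3.5.

For part (1), a fixed point exists if and only if $\mathfrak A\ne\emptyset$. Since $\mathfrak A$ has pure dimension $|v|$, this happens if and only if $V(\lambda)_\mu\neq0$. ∎

**Corollary 6.2.** *The algebra $\mathcal H$ is isomorphic to the graded dual $U(\mathfrak n)^*$, where $\mathfrak n\subset\mathfrak g$ is the positive part. In particular $\#B_v=\dim U(\mathfrak n)_v$.*

*Proof.* Send $h\in\mathcal H$ to the functional that takes $y\in U(\mathfrak n)$ to the degree zero part of $yh$. This map is multiplicative by the Leibniz rule, and injective by Corollary 5.3. The dimensions agree by Theorem A and (2), with $\lambda$ large. ∎

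## 7. Proof of Theorem B

Let $s:\mathbb A^v\to Z^v$ be the map $\iota^+$ for $v'=0$. A positive cocharacter contracts $Z^v$ onto $s(\mathbb A^v)$ along $\varpi$.

Recall the contraction principle [DG]. If $\mathbb C^\times$ contracts a variety onto a section $s$ along a map $\varpi$, then $s^!=\varpi_!$ and $s^*=\varpi_*$ on monodromic complexes. These functors then preserve purity.

Put
$$\Pi(q)=\prod_{\alpha>0}(1-qe^{-\alpha})^{-\operatorname{mult}\alpha}.$$

### 7.1. Zastava

**Proposition 7.1.** *We have*
$$\sum_vE(Z^v,\mathrm{IC})e^{-v}=\Pi(q),\qquad\sum_vE(\mathbb A^v,s^*\mathrm{IC})e^{-v}=\Pi(1).$$

*Proof.* The complex $\mathcal K_v=\varpi_!\mathrm{IC}=s^!\mathrm{IC}$ is pure of weight $0$.

**The stalk at $0$.** The fibre $Z_0^v$ is covered by the leaves of the $\mathring Z^{v'}$, embedded by $\iota^+$ with defect at $0$. These embeddings are Poisson. So the tangent spaces of the leaves are spanned by Hamiltonian fields of $Z^v$, and IC has locally constant cohomology along them.

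By Lemmas 2.4(4), 3.1 and 3.4, the stalk of $\mathcal K_v$ at $0$ lies in degrees $\le0$. Its degree zero part has dimension $\#B_v=\dim U(\mathfrak n)_v$.

**The main diagonal.** Decompose $\mathcal K_v$ by strict supports. For $v\ne0$, let $\Delta\cong\mathbb A^1$ be the set of divisors supported at one point. By translation invariance, the part of $\mathcal K_v$ supported in $\Delta$ is $\mathfrak p_v\otimes\mathbb Q_\Delta$ for a graded vector space $\mathfrak p_v$.

The stalk bound shows that $\mathfrak p_v$ lies in degrees $\le0$. On the other hand, $s^!\mathrm{IC}$ lies in perverse degrees $\ge1$, by the defining property of IC. So $\mathfrak p_v$ lies in degrees $\ge0$. Hence it lies in degree $0$.

**The other supports.** Suppose a support has generic point $\sum_{l=1}^r\beta_l[z_l]$, with distinct $z_l$. Near this point, $\mathcal K_v$ is étale locally $\boxtimes_l\mathcal K_{\beta_l}$, and the support lies in the product of the main diagonals.

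So the support is the image of the finite map $a:\mathbb A^r\to\mathbb A^v$, $(z_l)\mapsto\sum\beta_l[z_l]$. The corresponding summand of the underlying complex is
$$\big(a_*(\mathfrak p_{\beta_1}\otimes\dots\otimes\mathfrak p_{\beta_r}\otimes\mathbb Q_{\mathbb A^r})\big)^{\mathfrak S},$$
where $\mathfrak S$ permutes the equal $\beta_l$. It acts by permuting the factors, because factorization is commutative. No signs occur, since the $\mathfrak p_\beta$ and the generic stalks of IC lie in even degrees.

**Conclusion.** Put $\mathfrak p=\bigoplus\mathfrak p_\beta$. The stalk of $\mathcal K_v$ at $0$ is $(\operatorname{Sym}\mathfrak p)_v$, in degree $0$. By the Poincaré–Birkhoff–Witt theorem, $\dim\mathfrak p_\beta=\operatorname{mult}\beta$.

Also $H_c^{2r}(\mathbb A^v,\mathcal K_v)=(\operatorname{Sym}^r\mathfrak p)_v$, and the odd groups vanish. These groups are pure, by the contraction principle for dilations of $\mathbb A^v$. This gives the first formula.

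Finally, $H_c^*(\mathbb A^v,s^*\mathrm{IC})$ is dual to $H^*(\mathbb A^v,\mathcal K_v)$. The latter is the stalk at $0$, which is pure of weight $0$. This gives the second formula. ∎

### 7.2. A product formula

**Proposition 7.2.** *Let $\mathcal F^v$ be either the family $\mathrm{IC}_{Z^v}$ or the family $p_!\mathrm{IC}_{\mathcal M_\lambda^v}$. Then*
$$E(Z^v,\mathcal F^v)=\sum_{v'+\beta=v}E(\mathring Z^{v'},\mathrm{IC})\,E(\mathbb A^\beta,s^*\mathcal F^\beta).$$

*Proof.* By Lemma 3.1, the maps $\iota^+$ give a bijective morphism $\bigsqcup\mathring Z^{v'}\times\mathbb A^\beta\to Z^v$. So it suffices to show that the complexes
$$\mathcal G_1=(\iota^+)^*\mathcal F^v,\qquad\mathcal G_2=\mathrm{IC}\boxtimes s^*\mathcal F^\beta$$
on $\mathring Z^{v'}\times\mathbb A^\beta$ have the same $E$. This is clear for $v'=0$, so assume $v'\neq0$.

Let $U$ be the open set of pairs $(x,D)$ such that $\varpi(x)$ avoids both $0$ and $D$. On $U$, the map $\iota^+$ is factorization applied to $s(D)$ and a twist of $x$. Hence $\mathcal G_1|_U\cong\mathcal G_2|_U$.

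Let $\mathbb G_a$ translate $x$ and fix $D$. We claim that both complexes have constant cohomology along the orbits. This is clear for $\mathcal G_2$.

For $\mathcal G_1$, consider the function $h=M_{v'}(1)$ on $Z^v$. It restricts to $u_{S'}$ on $\mathring Z^{v'}\times\{D\}$. Its Hamiltonian flow there is translation at the constant nonzero speed $\pm u_{S'}$. This flow preserves $\mathrm{IC}_{Z^v}$.

The flow also lifts to $\mathcal M$, by Lemma 3.3. Indeed, in the unfolded rings, $\mathcal A_\lambda\cap u_S^{-1}\mathcal A^+$ is a finitely generated $\mathcal A^+$-module that generates $\mathcal A_\lambda$. It is stable under $\{h,\cdot\}$, because
$$\{h,u_S\}=u_S\sum_a\partial h/\partial w_a=0.$$
By base change, the flow therefore preserves $p_!\mathrm{IC}$ as well. The claim follows.

The equation $\sum_{a\in S'}w_a=0$ gives a slice for the translation action. So $\mathring Z^{v'}\times\mathbb A^\beta=Y\times\mathbb A^1$. By [KS, Prop. 2.7.8], each $\mathcal G_l$ is the pull-back of its direct image $\mathcal G_l'$ on $Y$.

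The set $U$ meets every orbit. So $Y$ has a finite partition into locally closed sets $Y_k$, with numbers $t_k$ such that $Y_k\times\{t_k\}\subset U$. The complexes $\mathcal G_1'$ and $\mathcal G_2'$ are isomorphic on each $Y_k$. Additivity of $E$ finishes the proof. ∎

Put $G=\sum_vE(\mathring Z^v,\mathrm{IC})e^{-v}$. For $\mathcal F=\mathrm{IC}$, Propositions 7.1 and 7.2 give $G=\Pi(q)/\Pi(1)$.

For $\mathcal F=p_!\mathrm{IC}$, note that $p^{-1}(s(\mathbb A^\beta))=\mathfrak A_{\chi^{-1}}$ with $\chi$ positive. By Corollary 3.5 and Theorem A,
$$E(\mathbb A^\beta,s^*p_!\mathrm{IC})=\dim V(\lambda)_{\lambda-\beta}.$$
Therefore
$$\sum_vE(\mathcal M_\lambda^v,\mathrm{IC})\,e^{\lambda-v}=\operatorname{ch}V(\lambda)\cdot\frac{\Pi(q)}{\Pi(1)}.$$
By the Weyl–Kac formula, the right side is $\sum_\mu m_\lambda^\mu(q)e^\mu$. This proves the first assertion of Theorem B.

### 7.3. Dominant weights

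Grade the unfolded algebra by
$$\deg w_a=2,\qquad\deg u_a=\lambda_\tau+\sum_{\tau'}(n_{\tau'\tau}-n_{\tau\tau'})v_{\tau'}\quad(a\in S_\tau).$$
This grading is $\sigma$-invariant. The modules $\mathcal E_m^\pm$ are graded, with lowest degree
$$\delta(m)=\sum_\tau m_\tau\lambda_\tau-\sum_{\tau,\tau'}c_{\tau\tau'}m_\tau(v_{\tau'}-m_{\tau'}).$$

Put $\mu_\tau=\lambda_\tau-\sum_{\tau'}c_{\tau\tau'}v_{\tau'}$, which equals $\langle h_i,\mu\rangle$ for $\tau\in i$. On the support of $v$ put $t_\tau=m_\tau/v_\tau\in[0,1]$. Expanding gives
$$\delta(m)=\sum_\tau v_\tau\big(t_\tau^2\lambda_\tau+t_\tau(1-t_\tau)\mu_\tau\big)+\tfrac12\sum_{\tau\ne\tau'}|c_{\tau\tau'}|\,v_\tau v_{\tau'}(t_\tau-t_{\tau'})^2 .$$

Let $\mu$ be a dominant weight of $V(\lambda)$. Then every term is nonnegative. If $\delta(m)=0$, then $t$ is constant on each connected component of the support of $v$, and it vanishes wherever $\lambda_\tau>0$.

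Each such component contains a vertex with $\lambda_\tau>0$. For the diagram $I$ this is [Kac, Lemma 11.2], and paths in $I$ lift to $J$. So $\delta(m)>0$ for all $m\ne0$.

Thus the grading contracts $\mathcal M$ to $o$. By the contraction principle, $H_c^k(\mathcal M,\mathrm{IC})$ is pure of weight $k$ and dual to $H^{-k}(\mathrm{IC}_o)$. Hence
$$\sum_k(-1)^k\dim H^{-k}(\mathrm{IC}_o)\,q^{k/2}=m_\lambda^\mu(q)\in\mathbb Z[q].$$
The odd terms must vanish. This completes the proofs of Theorem B and Corollary C. ∎
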